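\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.3cm]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\newcommand\T{\mathbb T}
\newcommand\Q{\mathbf Q^{n-2}}
\newcommand\Oscr{\mathscr O}
\newcommand\Gscr{\mathscr G}
\newcommand\Pscr{\mathscr P}
\newcommand\Ascr{\mathscr A}
\newcommand\Gr{\mathsf G}
\newcommand\Po{\mathsf P}
\newcommand\Flux{\mathrm{Flux}}
\newcommand\CMIf{\mathrm{CMI_{full}}}
\newcommand\CMIfc{\mathrm{CMI_{full}^c}}
\newcommand\Of{\mathscr O_{\mathrm{full}}}
\newcommand\Ofc{\mathscr O_{\mathrm{full}}^{\mathrm c}}

\begin{document}

\begin{center}
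{\bf\LARGE A characterisation of the Gauss maps\\[1mm] of complete minimal surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\ \
We prove that a meromorphic function on the unit disc is the Gauss map of a complete minimal surface in $\R^3$ if and only if it is not a quotient of two square-integrable holomorphic functions, and that every meromorphic function on the plane is such a Gauss map. We extend the characterisation to $\R^n$, $n\ge3$, and to open Riemann surfaces of finite topological type, where in one rigid case a period condition remains. For these surfaces we also show that the Gauss map assignment for complete full conformal minimal immersions is a Serre fibration precisely when no end is a puncture.

\smallskip
\noindent{\bf Keywords}\ \ Complete minimal surface, Gauss map, Bergman space, Gehring--Hayman inequality, Serre fibration

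\smallskip
\noindent{\bf Mathematics Subject Classification (2020)}\ \ Primary 53A10. Secondary 30F45, 30H20, 32E30

\smallskip
}
\end{quote}

\section{Introduction and main results}\label{sec:intro}

\noindent
A meromorphic function on an open Riemann surface $M$ is always the Gauss map of some conformal minimal immersion $M\to\R^3$ \cite{AFL}. Obstructions appear when the immersion is required to be complete. The best known is Fujimoto's theorem that the function, if nonconstant, omits at most four values \cite{Fu}; for others see Osserman \cite{Os}, Xavier \cite{Xa}, and Weitsman and Xavier \cite{WX}. Sufficient conditions on the plane and the disc were given by Su and Li (see \cite[Section 1]{AL}). To find a condition that is both necessary and sufficient is an old problem, recorded as open in \cite{AL} and \cite{ALo}.

Alarc\'on and L\'arusson \cite{AL} determined the weak homotopy type of the space of Gauss maps of complete surfaces. Their main tool was the theorem that the Gauss map assignment for full immersions, complete or not, is a Serre fibration, and they asked whether the same is true for complete immersions. Alarc\'on and L\'opez \cite{ALo} later showed that the assignment is open and that a generic Gauss map violates the Osserman curvature estimate.

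In this paper, we identify the space itself, and we settle the fibration question, for surfaces of finite topological type. Let $n\ge3$ and let $\Q\subset\C\mathbb P^{n-1}$ be the quadric $z_1^2+\cdots+z_n^2=0$. The Gauss map of a conformal minimal immersion $u:M\to\R^n$ is $\Gscr(u)=[\partial u_1:\cdots:\partial u_n]:M\to\Q$. For $n=3$ it is identified with the meromorphic function $\partial u_3/(\partial u_1-i\partial u_2)$. We write $A^p$ for the Bergman space of holomorphic functions on the unit disc $\D$ that are $p$-integrable with respect to area measure $dA$. Our first main result solves the problem for simply connected surfaces.

\begin{theorem}\label{th:disc}
{\rm(a)} A meromorphic function on $\D$ is the Gauss map of a complete conformal minimal immersion $\D\to\R^3$ if and only if it is not the quotient of two functions in $A^2$.

{\rm(b)} A holomorphic map $\D\to\Q$ is the Gauss map of a complete conformal minimal immersion $\D\to\R^n$ if and only if it cannot be written as $[f_1:\cdots:f_n]$ with $f_1,\ldots,f_n\in A^1$, common zeros being allowed.

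{\rm(c)} Every holomorphic map $\C\to\Q$ is the Gauss map of a complete conformal minimal immersion $\C\to\R^n$.
\end{theorem}

For example, the zeros of a nonzero function in $A^2$ that lie on a radius satisfy the Blaschke condition. Hence $\sin(\pi/(1-z))$ is the Gauss map of a complete minimal disc, although it is holomorphic at every boundary point but one.

The general statement needs some terminology. A \emph{lift} of a holomorphic map $G:M\to\Q$ is a nowhere vanishing holomorphic $1$-form $\Phi=(\phi_1,\ldots,\phi_n)$ with $G=[\phi_1:\cdots:\phi_n]$. Lifts exist, and any two differ by a factor in $\Oscr(M,\C^*)$. Let $\Pscr(\Phi)\in H^1(M,\C^n)$ be the class given by the periods of $\Phi$. The conformal minimal immersions with Gauss map $G$ and flux $F\in H^1(M,\R^n)$ are the maps $\Re\int\Phi$, where $\Phi$ is a lift with $\Pscr(\Phi)=iF$. Such an immersion is complete exactly when the length element $|\Phi|$ is complete, in which case we call $\Phi$ complete.

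Let $M$ have finite topological type. Each end has a neighbourhood with a conformal coordinate $z$ onto an annulus $A(s,r)=\{s<|z|<r\}$, $0<s<r\le\infty$, with $|z|\to r$ towards the end. The end is a \emph{hole} if $r<\infty$ and a \emph{puncture} if $r=\infty$. Write $\Phi=f\,dz$ there. We say that $G$ is \emph{tame} at the end if, for some $t\in(s,r)$,
\begin{align*}
&\int_{A(t,r)}|\varphi f|\,dA<\infty\ \text{ for some }\varphi\in\Oscr(A(t,r))\setminus\{0\} &&\text{(at a hole)},\\
&\int_{A(t,\infty)}|z|^{-1/2}\,\Delta\log|f|\,dA<\infty &&\text{(at a puncture)}.
\end{align*}
Otherwise $G$ is \emph{wild} at the end. These notions do not depend on the lift or on the coordinate. At a puncture, we call a lift \emph{slow} if $\log|f(z)|\le m(|z|)$ for large $|z|$, where $m\ge0$ is increasing and $\int^\infty m(x)x^{-3/2}\,dx<\infty$.

\begin{theorem}\label{th:finite}
Let $M$ be an open Riemann surface of finite topological type and $G:M\to\Q$ be holomorphic.

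{\rm(a)} If $G$ is tame at some hole, then $G$ is not the Gauss map of a complete conformal minimal immersion.

{\rm(b)} If $G$ is wild at every hole, and is wild at one end at least, then $G$ is the Gauss map of a complete conformal minimal immersion with vanishing flux. If $G$ is full, that is, if its image lies in no hyperplane, then the flux may be prescribed arbitrarily.

{\rm(c)} In the remaining case, all ends are punctures at which $G$ is tame. Then a lift is complete if and only if it is slow at every puncture and extends holomorphically across none. Up to constant factors there are at most countably many such lifts, and $G$ is the Gauss map of a complete conformal minimal immersion if and only if one of them has purely imaginary periods.
\end{theorem}

Thus, if $M$ has a hole, the Gauss maps of complete surfaces are exactly the maps that are wild at every hole.

As in \cite{AL}, let $\CMIf(M,\R^n)$ be the space of conformal minimal immersions with full Gauss map, $\CMIfc(M,\R^n)$ the subspace of complete ones, $\Of(M,\Q)$ the space of full holomorphic maps, and $\Ofc(M,\Q)=\Gscr(\CMIfc(M,\R^n))$. All carry the compact-open topology. Theorem 1.1 of \cite{AL} says that
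\begin{equation}\label{eq:AL}
(\Gscr,\Flux):\CMIf(M,\R^n)\to\Of(M,\Q)\times H^1(M,\R^n)
\end{equation}
is a Serre fibration. Here is its counterpart for complete immersions.

\begin{theorem}\label{th:fibration}
For an open Riemann surface $M$ of finite topological type and $n\ge3$, the following are equivalent.

{\rm(i)} No end of $M$ is a puncture.

{\rm(ii)} $(\Gscr,\Flux):\CMIfc(M,\R^n)\to\Ofc(M,\Q)\times H^1(M,\R^n)$ is a Serre fibration.

{\rm(iii)} $\Gscr:\CMIfc(M,\R^n)\to\Ofc(M,\Q)$ is a Serre fibration.
\end{theorem}

\begin{remark}
It is also asked in \cite{AL} whether each map in $\Ofc(M,\Q)$ is the Gauss map of a complete immersion with vanishing flux. By Theorem \ref{th:finite}, this is so if $M$ has finite topological type and a hole. It fails for the Gauss map $z$ of the catenoid on $\C^*$. By (c), the complete lifts of this map are $cz^k(1-z^2,i(1+z^2),2z)\,dz$ with $c\in\C^*$ and $k\in\{-1,-2,-3\}$, and each has a nonzero residue.
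\end{remark}

\begin{remark}
We do not solve the period problem in Theorem \ref{th:finite}(c), which includes the classical one for surfaces of finite total curvature. For surfaces of infinite topological type, Theorem \ref{th:disc} gives a necessary condition on the universal covering, but the characterisation and the fibration question remain open.
\end{remark}

The necessity of our conditions is the easy half. It is a form of Gaffney's Stokes theorem \cite{Ga} and is close in spirit to the use of integrability in \cite{Xa,WX}. Sufficiency rests on Theorem \ref{th:technical}, proved in Section \ref{sec:technical}. Theorems \ref{th:disc} and \ref{th:finite} are deduced in Section \ref{sec:proofs}, and Theorem \ref{th:fibration} in Section \ref{sec:fibration}. We control periods by period dominating multipliers as in \cite{AFL,AL}. For earlier uses of Baire's theorem in this subject, see \cite{ALo} and its references.

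\section{The main technical theorem}\label{sec:technical}

\noindent
Let $D_r=\{|z|<r\}$ and $\T=b\D$. On $\overline\D\setminus\{0\}$ we use the coordinates $z=e^{-y+i\theta}$. Let $\Gr_a(z)=\frac1{2\pi}\log\big|\frac{1-\bar az}{z-a}\big|$ be the Green function of $\D$, let $\Po_a(\theta)=\partial_y\Gr_a|_{y=0}$ be the Poisson kernel, and let $\Po[b]$ be the Poisson integral of a function $b$ on $\T$. We consider the following condition on a holomorphic map $f:A(s,r)\to\C^n\setminus\{0\}$:
\begin{equation}\label{eq:star}
\int_{A(t,r)\setminus(-\infty,0)}e^h|f|\,dA=\infty
\quad
\begin{array}{l}
\text{for all $t\in(s,r)$ and all harmonic}\\
\text{functions $h$ on $A(t,r)\setminus(-\infty,0)$.}
\end{array}
\end{equation}

\begin{theorem}\label{th:technical}
Let $1<r\le\infty$ and let $f:D_r\to\C^n\setminus\{0\}$ be a holomorphic map satisfying \eqref{eq:star}. Let $B\subset A(1,r)$ be a closed disc centred on the negative real axis, $L\subset\D$ be a closed disc centred at $0$, $\epsilon,R>0$, and $N\in\Z$. Then there are a smoothly bounded closed Jordan domain $\Omega\subset D_r\setminus B$ with $L\subset\mathring\Omega$ and a function $H$, holomorphic near $\Omega$, such that $|H|<\epsilon$ on $L$ and
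\[
\int_\gamma(1+|z|)^{-N}|e^Hf|\,|dz|>R\quad\text{for every path $\gamma$ in $\Omega$ from $0$ to $b\Omega$.}
\]
\end{theorem}

Area integrals and distances are linked by the next lemma. For the derivative of a univalent function it follows from the Gehring--Hayman inequality \cite{GH}. The point is that on average univalence is not needed.

\begin{lemma}\label{lem:GH}
Let $f:\D\to\C^n$ be bounded and holomorphic, and let $d$ be the distance from $0$ with respect to $|f||dz|$, extended continuously to $\overline\D$. Then
\[
\int_\D|f|\,dA\le C\int_\T d(\zeta)\,|d\zeta|,
\]
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:technical} assuming Lemma \ref{lem:GH}]
We attach $k$ large regions to $\D$ through narrow gates of variable width. A fixed point theorem then chooses the widths and a metric at the same time, so that every boundary point is at distance about $R$ from $0$ while the metric on $L$ is under control.

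Our domain $\Omega$ will avoid $(-\infty,-1]$. Off this ray, $(1+|z|)^{-N}|\exp(\frac\epsilon4(1+z)^{1/4})|$ has a positive lower bound. Since we may add $\frac\epsilon4(1+z)^{1/4}$ to $H$, and $\epsilon$ and $R$ are arbitrary, we may assume that $N=0$. Multiplying $f$ by a constant, we may also assume that the smooth subharmonic function $\ell=\log|f|$ is nonnegative on $\T$. Let $k$ be a large integer. Constants denoted by $C$ are independent of $k$.

\smallskip\noindent\emph{Step 1: a family of discs.}
For $j=1,\ldots,k$, let $\theta_j=-\pi+(2j-1)\pi/k$, $\zeta_j=e^{i\theta_j}$, and
\[
T_j=\{0\le y\le1/k,\ |\theta-\theta_j|\le3\pi/(2k)\}\subset\overline\D.
\]
Consider a number $\eta\in(0,\pi/k)$ and continuous functions $-\pi\le\alpha_0<\cdots<\alpha_k\le\pi$ on an interval $[1,x_k]\subset[1,r)$ with $\alpha_j(1)=-\pi+2\pi j/k$, all to be chosen below. For $\tau\in[0,1]^k$, set
\begin{gather*}
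J_j(\tau_j)=\{e^{i\theta}:|\theta-\theta_j|<\tau_j\eta\},\quad
V_j=\{xe^{i\theta}:1<x<x_k,\ \alpha_{j-1}(x)<\theta<\alpha_j(x)\},\\
W_\tau=\D\cup\bigcup_{\tau_j>0}\big(J_j(\tau_j)\cup V_j\big).
\end{gather*}
The domain $W_\tau$ is simply connected. Let $\rho_\tau:W_\tau\to\D$ be the Riemann map with $\rho_\tau(0)=0$ and $\rho_\tau'(0)>0$. By Carath\'eodory's kernel theorem, $\rho_\tau^{-1}$ depends continuously on $\tau$.

Let $\varpi:W_\tau\to\overline\D$ be the identity on $\D$ and equal to $\zeta_j$ on $J_j(\tau_j)\cup V_j$. We claim that
\begin{equation}\label{eq:gates}
\sup_{W_\tau}|\rho_\tau-\varpi|\to0\quad\text{as }\eta\to0,\text{ uniformly in $\tau$, $x_k$, and the $\alpha_j$.}
\end{equation}
Indeed, by the Schwarz lemma and Koebe's theorems, $1/16\le|\rho_\tau(z)/z|\le1$ on $\D$. The bounded harmonic function $\log|\rho_\tau(z)/z|$ has boundary values $0$ off the gates $J_j(\tau_j)$. Fix a small $\delta>0$. By the Herglotz formula, if $\eta$ is small, then $|\rho_\tau(z)-z|<\delta$ for all $z\in\D$ with $\min_j|z-\zeta_j|\ge\delta$. The crosscut $\D\cap\{|z-\zeta_j|=\delta\}$ of $W_\tau$ is then mapped into $\{|z-\zeta_j|<2\delta\}$. Hence so is the part of $W_\tau$ that it separates from $0$. This proves \eqref{eq:gates}.

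For $c\in(0,1)$ put $\phi_\tau(z)=\rho_\tau^{-1}(cz)$, $f_\tau=(f\circ\phi_\tau)\phi_\tau'$, and $\ell_\tau=\log|f_\tau|$. By \eqref{eq:gates} we can fix $\eta$, before choosing the $\alpha_j$, so that the following hold for all $\tau$ and all $c$ close to $1$.
\begin{itemize}
\item[(P1)] $|\phi_\tau-z|+|\phi_\tau'-1|+|\ell_\tau-\ell|+|\Delta\ell_\tau-\Delta\ell|<1/k$ for $|z|\le e^{-1/(2k)}$.
\item[(P2)] If $\tau_j=0$, then $\phi_\tau(T_j)\subset\D\cap\{|z-\zeta_j|<10/k\}$.
\end{itemize}
For (P2), note that $T_j$ contains no $\zeta_i$ with $i\ne j$.

Now we choose the $\alpha_j$. Take $x_0<r$ with $B\subset A(1,x_0)$ and define them on $[1,x_0]$ so that the regions between their graphs miss $B$. Suppose that they have been defined on $[1,x_{j-1}]$, where $1\le j\le k$. Let $W$ be the domain
\[
\D\cup J_j(1)\cup\{xe^{i\theta}:1<x\le x_{j-1},\ \alpha_{j-1}(x)<\theta<\alpha_j(x)\}\cup\big(A(x_{j-1},r)\setminus(-\infty,0)\big).
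\]
There is a domain $U_j\Subset W$ containing $0$ such that
\begin{equation}\label{eq:U}
|\varphi(0)|\le\frac1k\int_{U_j}|\varphi f|\,dA\quad\text{for all }\varphi\in\Oscr(U_j,\C^*).
\end{equation}
Otherwise, exhausting $W$ and using the theorems of Montel, Hurwitz, and Fatou, we would get $\varphi\in\Oscr(W,\C^*)$ with $\varphi(0)=1$ and $\int_W|\varphi f|\,dA\le k$, contrary to \eqref{eq:star}. As $\overline U_j$ is compact in $W$, we can extend $\alpha_0,\ldots,\alpha_k$ to an interval $[1,x_j]$, $x_{j-1}<x_j<r$, so that $\overline U_j\setminus\overline\D$ lies in $\{x<x_j,\ \alpha_{j-1}(x)<\theta<\alpha_j(x)\}$.

After $k$ steps we have $U_j\Subset\D\cup J_j(1)\cup V_j$ for every $j$. By the Schwarz--Pick lemma, the sets $\rho_\tau(U_j)$ with $\tau_j=1$ lie in a fixed compact subset of $\D$. So we can fix $c$ such that, besides (P1) and (P2), we have
\begin{itemize}
\item[(P3)] If $\tau_j=1$, then $U_j\subset\phi_\tau(\D)$.
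\end{itemize}

\smallskip\noindent\emph{Step 2: the fixed point.}
For $\tau\in[0,1]^k$ and a continuous function $b\ge0$ on $\T$, let
\[
v=\ell_\tau+\Po[b-\ell_\tau].
\]
This function is subharmonic, continuous on $\overline\D$, and equal to $b$ on $\T$. Moreover, $e^v=|e^hf_\tau|$ for some $h\in\Oscr(\D)$. Let $d:\overline\D\to\R$ be the distance from $0$ in the metric $e^v|dz|$. Since $v\ge\ell_\tau-\Po[\ell_\tau]$, the curvature $-e^{-2v}\Delta\ell_\tau$ is at least $-\kappa^2$ for some $\kappa>0$ independent of $\tau$ and $b$. Fix $\Lambda>0$ with
\begin{equation}\label{eq:Lambda}
e^\Lambda>4\sinh(\kappa R)/\kappa.
\end{equation}

Take a smooth partition of unity $\chi_1(\theta),\ldots,\chi_k(\theta)$ on $\T$, with $\chi_j$ supported in $|\theta-\theta_j|\le3\pi/(2k)$ and $|\chi_j''|\le Ck^2$. Fix a smooth function $\beta:\R\to[0,1]$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$, and write $\beta_k=\beta(ky)$. Define
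\[
\sigma_j=\int_\T b\chi_j\,d\theta-\int_\D y\beta_k\chi_j\,\Delta v\,dA .
\]
The map
\[
(\tau,b)\longmapsto\Big(\big(\beta(-k^2\sigma_j-1)\big)_{j=1}^k,\ \Lambda\,\beta(d|_\T-R)\Big)
\]
is a continuous self-map of the closed convex set $[0,1]^k\times\{b\in\mathscr C(\T):0\le b\le\Lambda\}$. Its image is relatively compact, because $v\le\Lambda$ and so $d$ is $e^\Lambda$-Lipschitz. By Schauder's theorem it has a fixed point $(\tau,b)$, which we keep from now on. (The condition on $b$ is an intrinsic version of Beurling's boundary problem \cite{Be}.) We claim that
\begin{equation}\label{eq:d}
R<d\le R+1+2\pi\quad\text{on }\T.
\end{equation}

At points of $\T$ where $d>R+1$ we have $b=0$. This cannot happen on all of $\T$, for then $v\le0$ and $d\le1$. So each such point is joined to a point where $d\le R+1$ by an arc of $\T$ on which $e^v=1$. This gives the upper bound.

For the lower bound we argue as in Osserman's version of the Schwarz lemma \cite{Os2}. Suppose that $d_0=\min_\T d=d(\zeta)\le R$. Then $v(\zeta)=\Lambda$. Let $\psi(t)=\log\tanh(\kappa t/2)$, so $\psi'(t)=\kappa/\sinh(\kappa t)$. On $\{0<d<d_0\}\subset\D$, the Laplacian comparison theorem gives $e^{-2v}\Delta d\le\kappa\coth(\kappa d)$ in the weak sense, so $\psi\circ d$ is superharmonic there. The subharmonic function $\log|z|-\psi\circ d$ is bounded near $0$. By the maximum principle,
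\[
\log\frac1{|z|}\ge\psi(d_0)-\psi(d(z))\ge\frac{\kappa\,(d_0-d(z))}{\sinh(\kappa R)}\quad\text{if }0<d(z)<d_0.
\]
For small $\delta>0$ we have $e^v\ge e^\Lambda/2$ within Euclidean distance $\delta$ of $\zeta$. Hence there is a point $z$ with $|z-\zeta|=\delta$ and $d(z)\le d_0-\delta e^\Lambda/2$. As $\log(1/|z|)\le2\delta$, this contradicts \eqref{eq:Lambda}, and \eqref{eq:d} is proved.

Lemma \ref{lem:GH} and \eqref{eq:d} now give a bound that is independent of $k$:
\begin{equation}\label{eq:L1}
\int_\D e^v\,dA\le C.
\end{equation}

\smallskip\noindent\emph{Step 3: control in the interior.}
Suppose that $\sigma_j\le-2k^{-2}$. Then $\tau_j=0$, so by (P2) and $b\ge0$,
\[
\sigma_j\ge-\frac1k\int_{T_j}\Delta v\,dA=-\frac1k\int_{\phi_\tau(T_j)}\Delta\ell\,dA\ge-Ck^{-3}.
\]
This is absurd for large $k$. Hence $\sigma_j>-2k^{-2}$ for all $j$.

Let $a$ range over a fixed compact subset of $\D$. Put $\chi=\sum_j\Po_a(\theta_j)\chi_j$ and $q=\Gr_a-y\chi$. The Riesz formula $v(a)=\int_\T b\Po_a\,d\theta-\int_\D\Gr_a\Delta v\,dA$ and Green's formula for $v$ and $\beta_kq$, which vanishes on $\T$, give
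\begin{equation}\label{eq:Riesz}
v(a)=\sum_j\Po_a(\theta_j)\sigma_j-\int_\D(1-\beta_k)\Gr_a\,\Delta v\,dA-\int_\D v\,\Delta(\beta_kq)\,dA.
\end{equation}
For $a=0$ we have $q=0$, so \eqref{eq:Riesz} and (P1) show that $v(0)\ge-C$.

Suppose next that $\sigma_j\ge-k^{-2}$. Then $\tau_j=1$. By (P3) we may apply \eqref{eq:U} to $\varphi=(e^h/\phi_\tau')\circ\phi_\tau^{-1}$, and we obtain
\[
\frac{e^{v(0)}}{|f(0)|\,|\phi_\tau'(0)|^2}=|\varphi(0)|\le\frac1k\int_{\phi_\tau(\D)}|\varphi f|\,dA=\frac1k\int_\D e^v\,dA\le\frac Ck.
\]
This too is absurd for large $k$. Therefore $\sum_j|\sigma_j|\le2/k$.

On the ring $S_k=\{0<y\le1/k\}$ we have $|\chi-\Po_a|\le C/k$ and, since $\sum\chi_j''=0$, also $|\chi''|\le Ck$. Thus $|\partial_yq|\le C/k$, $|q|\le C/k^2$, and $|\Delta q|\le C$ on $S_k$, so $|\Delta(\beta_kq)|\le C$. Using $v^+\le e^{v/2}$, the Cauchy--Schwarz inequality, \eqref{eq:L1}, and the fact that the circular means of $v$ are at least $v(0)\ge-C$, we get
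\[
\int_{S_k}|v|\,dA=2\int_{S_k}v^+dA-\int_{S_k}v\,dA\le Ck^{-1/2}.
\]
So, as $k\to\infty$, the first and third terms on the right of \eqref{eq:Riesz} tend to $0$. By (P1), the second tends to $-\int_\D\Gr_a\Delta\ell\,dA=\ell(a)-\Po[\ell](a)$. The convergence is locally uniform in $a\in\D$.

Let $\tilde h\in\Oscr(\D)$ have real part $v-\ell_\tau+\Po[\ell]$ and be real at $0$. Then $\tilde h\to0$ and $\phi_\tau\to\mathrm{id}$ locally uniformly as $k\to\infty$. Also $|e^{\tilde h}f_\tau|\ge e^v$, since $\Po[\ell]\ge0$. In view of \eqref{eq:d}, the function $H=\tilde h\circ\phi_\tau^{-1}$ and the domain $\Omega=\phi_\tau(\overline D_t)$ have the required properties if $k$ is large and $t<1$ is close to $1$.
\end{proof}

For the proof of Lemma \ref{lem:GH} we need a uniform version of MacLane's theorem that functions of moderate growth have no Koebe arcs \cite{Ma}.

\begin{claim}\label{cl:Koebe}
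There is $c=c(n)>0$ with the following property. If $g:\D\to\C^n$ is holomorphic, $|g(0)|=1$, and $|g(z)|\le4(1-|z|)^{-4}$, then $\int_\gamma|g||dz|\ge c$ for every path $\gamma$ in $\D$ of Euclidean diameter at least $1/18$.
\end{claim}

\begin{proof}
Otherwise there are such $g_j$ and $\gamma_j$ with $\epsilon_j=\int_{\gamma_j}|g_j||dz|\to0$. Let $F_j$ be a primitive of $g_j$ vanishing at a point of $\gamma_j$, and let $E_j=F_j/(1+|F_j(0)|)$. Then
\[
|E_j|\le\epsilon_j\text{ on }\gamma_j,\qquad|E_j(z)|\le2(1-|z|)^{-3},\qquad|E_j(0)|+|E_j'(0)|=1.
\]
Along a subsequence, $E_j\to E\not\equiv0$ locally uniformly, and $\gamma_j$ converges in the Hausdorff metric to a nondegenerate continuum $X$. Since $E=0$ on $X\cap\D$ and $X$ has no isolated points, $X\subset\T$. Passing to a further subsequence, all $\gamma_j$ cross a fixed sector $S$ of $\D$, bounded by the radii to two points $\xi_1,\xi_2\in\T$. Let $\omega$ be the harmonic measure in $S$ of its circular side. On the part of $S$ that $\gamma_j$ separates from $\T$, the maximum principle gives
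\[
\log|(z-\xi_1)^3(z-\xi_2)^3E_j(z)|\le C+\omega(z)\log\epsilon_j .
\]
Hence $E=0$ on $S$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:GH}]
We may assume that $f\not\equiv0$. As in Luecking's work on dominating sets \cite{Lu}, we first show that the integral is carried by points at which $f$ is comparatively large. Let $a(z)=(1-|z|^2)|f(z)|$ and let $\varrho$ be the hyperbolic distance, normalised by $\varrho(0,z)=\log\frac{1+|z|}{1-|z|}$. Call $z\in\D$ \emph{good} if $a(w)\le a(z)e^{3\varrho(z,w)}$ for all $w\in\D$. For each $x\in\D$, the function $z\mapsto a(z)e^{-3\varrho(x,z)}$ has a maximum, which is at least $a(x)$. By the triangle inequality it is attained at a good point. So if $Z$ is a maximal $1$-separated set of good points, then
\[
a(x)\le e^6\sum_{z\in Z}a(z)e^{-3\varrho(x,z)}\quad\text{for all }x\in\D.
\]
Let $d\lambda=(1-|x|^2)^{-2}dA$ be the invariant measure. We have $1-|x|^2\le e^{\varrho(x,z)}(1-|z|^2)$, and $\int e^{-2\varrho(x,z)}d\lambda(x)$ is a finite constant. Therefore
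\begin{equation}\label{eq:good}
\int_\D|f|\,dA=\int_\D a(x)(1-|x|^2)\,d\lambda(x)\le C\sum_{z\in Z}a(z)(1-|z|).
\end{equation}

For $\zeta\in\T$ let $Z(\zeta)=\{z\in Z:|z-\zeta|<2(1-|z|)\}$. Take $z\in Z(\zeta)$, and put $t=1-|z|$ and $\mu(w)=(z-w)/(1-\bar zw)$. A path from $0$ to a point close to $\zeta$ has a subpath $\gamma_z$ crossing the ring $\{t/2\le|w-\zeta|\le t\}$. The endpoints $w,w'$ of $\gamma_z$ satisfy
\[
|\mu(w)-\mu(w')|=\frac{(1-|z|^2)|w-w'|}{|1-\bar zw||1-\bar zw'|}\ge\frac{t\cdot t/2}{(3t)^2}=\frac1{18}.
\]
As $z$ is good, Claim \ref{cl:Koebe} applies to $g=(f\circ\mu)\mu'/a(z)$ and the path $\mu(\gamma_z)$. It gives $\int_{\gamma_z}|f||dw|\ge c\,a(z)$. Since $Z$ is separated, the rings belonging to the points of $Z(\zeta)$ have uniformly bounded overlap. Hence $\sum_{z\in Z(\zeta)}a(z)\le Cd(\zeta)$. The arc $\{\zeta:z\in Z(\zeta)\}$ has length at least $2(1-|z|)$, so integration over $\T$ and \eqref{eq:good} complete the proof.
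\end{proof}

\section{Proofs}\label{sec:proofs}

\noindent
We first study a single end. In the next four lemmas, $z$ is a coordinate onto $A(s,r)$ at that end and $\Phi=f\,dz$ is a lift of $G$.

\begin{lemma}\label{lem:necessary}
If $G$ is tame at a hole, then $\Phi$ is not complete.
\end{lemma}

\begin{proof}
Let $\varphi$ be as in the definition. After increasing $t$ and multiplying $\varphi$ by a power of $z$, we have $I=\int_{|z|=t}\varphi\,dz\ne0$. Let $d$ be the $|\Phi|$-distance to the circle $|z|=t$. If $\Phi$ is complete, then $\chi=\max(1-d/R,0)$ has compact support in $\{t\le|z|<r\}$ for every $R>0$. By Stokes' theorem,
\[
|I|=\Big|\int_{A(t,r)}d\chi\wedge\varphi\,dz\Big|\le\frac1R\int_{A(t,r)}|\varphi f|\,dA.
\]
Letting $R\to\infty$ gives a contradiction.
\end{proof}

\begin{lemma}\label{lem:wild}
If \eqref{eq:star} fails for both $f(z)$ and $f(-z)$, then $G$ is tame at the end. At a hole, one can then take $\varphi=e^a$ with $a$ holomorphic.
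\end{lemma}

\begin{proof}
For some $t$ there are harmonic functions $h_1$ on $A(t,r)\setminus(-\infty,0)$ and $h_2$ on $A(t,r)\setminus(0,\infty)$ such that the subharmonic functions $v_j=h_j+\log|f|$ have integrable exponentials.

Let $r=\infty$. By the sub-mean value inequality for $e^{v_1}$, the function $v_1$ is bounded above on $\{\Re\sqrt z>c\}$ for large $c$. Its Riesz measure therefore satisfies the Blaschke condition in this half-plane of the variable $\sqrt z$. In particular, $|z|^{-1/2}\Delta\log|f|$ is integrable near $\infty$ on $\{\Re z\ge0\}$. The function $v_2$ gives the same on $\{\Re z\le0\}$.

Let $r<\infty$, say $r=1$. We shall glue $h_1$ and $h_2$. If $\phi$ maps $\D$ conformally onto the domain of $v_j$, then $v_j\circ\phi+2\log|\phi'|$ is subharmonic with integrable exponential, so it is integrable. Since $\phi^{-1}$ extends conformally across $\T$ near $\pm i$, the function $v_j$ is integrable near $\pm i$. Hence so is the harmonic function $w=h_1-h_2=v_1-v_2$. By Fubini's theorem, there are $\theta_\pm$ close to $\pm\pi/2$ and a small $y_0>0$ such that
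\[
\int_{\Gamma_\pm(4)}\frac{|w|}y\,dA<\infty,\quad\text{where }\Gamma_\pm(c)=\{|\theta-\theta_\pm|<cy,\ y<cy_0\}.
\]
On the annulus $\{0<y<y_0\}$ take a smooth function $0\le\chi\le1$ with $|\nabla\chi|\le C/y$ and $|\Delta\chi|\le C/y^2$ which, outside the two cones $\Gamma_\pm(1)$, equals $1$ on the right-hand component and $0$ on the left-hand one. Put $\tilde h=\chi h_1+(1-\chi)h_2$. By convexity, $e^{\tilde h}|f|$ is integrable.

The function $\Delta\tilde h$ vanishes outside the cones. Inside them it equals $w\Delta\chi+2\nabla\chi\cdot\nabla w$, so it is bounded by $Cy^{-4}$ times the integral of $|w|$ over the disc of radius $y/2$ about the point in question. Hence
\[
|\Delta\tilde h|\le Cy^{-3}\quad\text{and}\quad\int y\,|\Delta\tilde h|\,dA<\infty.
\]
Let $U(z)=\int\Gr_z\,\Delta\tilde h\,dA$. For $a\in\Gamma_\pm(1)$ with $|z-a|\ge(1-|a|)/2$ we have
\[
\Gr_z(a)\le C\frac{(1-|a|)(1-|z|)}{|1-\bar az|^2}\le C(1-|a|)\Po_z(\theta_\pm).
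\]
The remaining points $a\in\Gamma_\pm(1)$ contribute at most $C/(1-|z|)$ to $|U(z)|$, and they occur only when $\Po_z(\theta_\pm)$ is comparable to $1/(1-|z|)$. Thus $|U(z)|\le C(\Po_z(\theta_+)+\Po_z(\theta_-))$. So the function
\[
h=\tilde h+U-C\big(\Po_z(\theta_+)+\Po_z(\theta_-)\big)
\]
is harmonic on the annulus and satisfies $h\le\tilde h$. Write $h=c\log|z|+\Re a$ with $a$ holomorphic. Then $e^af$ is integrable.
\end{proof}

\begin{lemma}\label{lem:extend}
There are $N\in\Z$, $t<r$, and a holomorphic map $f^*:D_r\to\C^n\setminus\{0\}$ such that $|f^*|/|z^Nf|$ lies between two positive constants on $A(t,r)$.
\end{lemma}

\begin{proof}
Ignore the components of $f$ that vanish identically, and choose $t$ so that the others have no zeros on $|z|=t$. By the theorems of Weierstrass and Laurent, $f_j=z^{m_j}e^{a_j}f_j^+$ on $A(t,r)$, where $m_j\in\Z$, $a_j$ is bounded, and $f_j^+\in\Oscr(D_r)$ has no zeros in $\overline D_t$. Take $N=-\min m_j$ and $f_j^*=z^{N+m_j}f_j^+$.
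\end{proof}

At tame punctures we use three known facts.
\begin{itemize}
\item \emph{Beurling's estimate} (see \cite[Chapter III]{GM}). If the complement of a domain $T\subset\C$ meets every circle centred at $0$, then the harmonic measure of $\{|z|=x\}$ in $T\cap D_x$ at a fixed point is $O(x^{-1/2})$.
\item \emph{Wiman's theorem}, which follows from it. An entire function $F$ with $\log^+|F|=o(|z|^{1/2})$ that is bounded on a path to $\infty$ is constant.
\item \emph{The theorem of Lewis, Rossi, and Weitsman} \cite{LRW}. If $w$ is subharmonic on $\C$ and $\max_{|z|=x}w/\log x\to\infty$, then there is a path $\gamma$ to $\infty$ along which $w\to\infty$ and $\int_\gamma e^{-w}|dz|<\infty$.
\end{itemize}

\begin{lemma}\label{lem:tame}
Let $G$ be tame at a puncture.

{\rm(i)} There is an entire function $a$ such that $e^{-a}\Phi$ is slow.

{\rm(ii)} $\Phi$ is complete at the puncture if and only if it is slow and does not extend holomorphically across the puncture.

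{\rm(iii)} The quotient of two slow lifts is meromorphic at the puncture.
\end{lemma}

\begin{proof}
Let $\mu$ be the Riesz measure of $\log|f|$ on $A(t,\infty)$ and let $m(x)=\int\log(1+x/|\zeta|)\,d\mu(\zeta)$. Tameness gives $\int_1^\infty m(x)x^{-3/2}dx<\infty$. The function $\log|f|-\int\log|1-z/\zeta|\,d\mu(\zeta)$ is harmonic on $A(t,\infty)$, so it equals $\Re a+O(\log|z|)$ with $a$ entire. This proves (i).

Suppose that $\Phi$ is slow and that some path $\gamma$ to $\infty$ has finite length. Since the majorant in the definition of slowness is increasing, $\log^+|f|=o(|z|^{1/2})$. For each component $f_j$, choose $(c_0,c_1)\ne(0,0)$ so that $(c_0+c_1/z)f_j$ has zero residue and hence has a primitive. The primitive is bounded on $\gamma$. By Wiman's theorem, the entire part of its Laurent series is constant. So $\Phi$ is meromorphic at $\infty$, and it has no pole because $\gamma$ has finite length. This proves sufficiency in (ii).

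Now let $\Phi$ be complete at the puncture, so that it certainly does not extend, and let $f_0\,dz$ be any slow lift. After multiplying $f_0$ by a function meromorphic at $\infty$, we have $f=e^hf_0$ with $h$ entire. Let $\log|f_0|\le m(|z|)$ on $A(t,\infty)$, with $m$ as in the definition of slowness. We show that $h$ is constant.

If it is not, choose $c<\min_{|z|\le t}\Re h$, a component $T$ of $\{\Re h<c\}$, and $z_0\in T$. By the maximum principle, $T$ contains no circle centred at $0$. Let $\omega_j$ be the harmonic measure of $\{|z|=2^j\}$ in $T\cap D_{2^j}$, extended by $1$ to the rest of $T$. It is superharmonic, and $\omega_j(z_0)\le C2^{-j/2}$. So for large $j_0$, the superharmonic function $U=\sum_{j\ge j_0}m(2^{j+1})\omega_j$ satisfies
\[
U(z_0)<c-\Re h(z_0)\quad\text{and}\quad m(|z|)\le U(z)+m(2^{j_0})\ \text{ on }T.
\]
Let $w=\max(c-\Re h-U,0)$ on $T$ and $w=0$ elsewhere. Then $w$ is subharmonic on $\C$, and $0<w(z_0)\le C2^{-j/2}\max_{|z|=2^j}w$. Hence the theorem of Lewis, Rossi, and Weitsman applies. Where $w>0$ we have $|f|\le Ce^{-w}$, so we get a path to $\infty$ of finite length, a contradiction.

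Thus a complete lift is a meromorphic multiple of every slow lift, which finishes (ii). Part (iii) follows, because a slow lift becomes complete when multiplied by a high power of $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:finite}]
Part (a) is Lemma \ref{lem:necessary}. Part (c) follows from Lemma \ref{lem:tame}, since a meromorphic function on the compactification of $M$ is determined up to a constant factor by its divisor.

We prove (b). Let $F=0$, or let $F\in H^1(M,\R^n)$ be arbitrary if $G$ is full. Let $\Sigma$ be the set of punctures at which $G$ is tame. Then $Y=M\cup\Sigma$ is an open Riemann surface, and $G$ is wild at all its ends. We use wildness only through its consequence, given by Lemma \ref{lem:wild}, that \eqref{eq:star} holds at each end of $Y$, possibly after replacing $z$ by $-z$.

\smallskip\noindent\emph{Step 1: the periods.}
Holomorphic line bundles on $Y$ are trivial, so Lemma \ref{lem:tame}(i) gives a lift $\Phi$ on $M$ that is slow at every point of $\Sigma$. Let $V\subset\C^n$ be the span of its values. Multiply $\Phi$ by a function in $\Oscr(M,\C^*)$ with poles of high order on $\Sigma$. Since $V^*$ has finite dimension, we thereby arrange that
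\begin{equation}\label{eq:poles}
\begin{array}{c}
\text{for all $x\in\Sigma$ and $\lambda\in V^*\setminus\{0\}$, the form $\lambda\circ\Phi$ has}\\
\text{a multiple pole or an essential singularity at $x$.}
\end{array}
\end{equation}
Both properties survive multiplication by $\Oscr(Y,\C^*)$. By Lemma \ref{lem:tame}(ii), they imply completeness at $\Sigma$.

Let $\Gamma\subset M$ be a bouquet of piecewise smooth loops onto which $Y$ deformation retracts. Let $S$ be the disjoint union of $\Gamma$ and small closed discs $\Delta_x$ about the points $x\in\Sigma$. The loops of $\Gamma$ and the circles $b\Delta_x$ form a basis of $H_1(M,\Z)$. So $\Pscr(a\Phi)\in H^1(M,V)$ is defined for $a$ in the algebra $\Ascr(S)$ of continuous functions on $S$ that are holomorphic in the interior. The set $S$ is Runge in $Y$, so $\Oscr(Y)$ is dense in $\Ascr(S)$ by the Mergelyan--Bishop theorem.

For each $h\in\Ascr(S)$, the linear map $a\mapsto\Pscr(ae^h\Phi)$ is onto $H^1(M,V)$. Indeed, let $\lambda\in V^*\setminus\{0\}$. Then $\lambda\circ\Phi$ does not vanish identically on any arc of $\Gamma$. Also, by \eqref{eq:poles}, $\int_{b\Delta_x}ae^h\lambda\circ\Phi\ne0$ for some $a\in\Ascr(\Delta_x)$, even with $a(x)=0$. Thus $h\mapsto\Pscr(e^h\Phi)$ is a submersion on $\Ascr(S)$.

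By \cite[Theorem 1.1]{AFL}, $G$ is the Gauss map of a conformal minimal immersion with flux $F$, so $\Pscr(\varphi\Phi)=iF$ for some $\varphi\in\Oscr(M,\C^*)$. Let $a=\varphi$ on $\Gamma$. By the previous paragraph, we can define $a$ on the discs so that $a(x)=1$ and $\Pscr(a\Phi)=iF$. Shrinking the discs does not change the periods and makes $a$ zero-free. Write $a=\varphi_0e^h$ with $\varphi_0\in\Oscr(Y,\C^*)$ and $h\in\Ascr(S)$, and replace $\Phi$ by $\varphi_0\Phi$. Approximate $h$ by an element of $\Oscr(Y)$, and correct the periods by the submersion property, using finitely many directions in $\Oscr(Y)$. This shows that the closed subset
\[
X=\{h\in\Oscr(Y):\Pscr(e^h\Phi)=iF\}
\]
of the Fr\'echet space $\Oscr(Y)$ is not empty.

\smallskip\noindent\emph{Step 2: completeness.}
Fix an end $E$ of $Y$, a circle $|z|=s_0$ in its coordinate annulus, and $R>0$. Let $X(E,R)$ be the set of $h\in X$ such that, for some $t<r$, the $|e^h\Phi|$-distance across $A(s_0,t)$ exceeds $R$. This set is open in $X$, and we shall show that it is dense. By Baire's theorem, $e^h\Phi$ is then complete for a dense set of $h\in X$, which proves (b).

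Replacing $\Phi$ by $e^h\Phi$, it suffices to assume that $0\in X$ and to approximate $0$ on a compact set $K\supset S$. After rescaling $z$, and changing its sign if necessary, we may assume the following: $s_0<s<s'<1<r$, the set $K$ misses $\{s\le|z|<r\}$, the conclusion of Lemma \ref{lem:extend} holds on $A(s,r)$, and $f$ satisfies \eqref{eq:star}. Then $f^*$ satisfies \eqref{eq:star} as well. Fix a disc $B$ as in Theorem \ref{th:technical}. Apply that theorem to $f^*$ and $N$, with $L=\overline D_{s'}$ and with $1/k$ and $k$ in place of $\epsilon$ and $R$. We obtain $\Omega_k$ and $H_k$ for $k=1,2,\ldots$.

Form an open Riemann surface $Y^*$ by gluing the disc $\{|z|>s\}\cup\{\infty\}$ to $Y$ at $E$ and removing the centre of $B$. The set $Z=(\{|z|\ge s\}\cup\{\infty\})\setminus\mathring B$ is compact in $Y^*$, and $S$ is Runge in $Y^*$. By Step 1, there are $a_1,\ldots,a_m\in\Oscr(Y^*)$ such that $\zeta\mapsto\Pscr(e^{\sum\zeta_ja_j}\Phi)$ is a submersion at $0\in\C^m$.

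Let $\chi$ be a smooth function on $Y^*$, equal to $1$ on $\{|z|\ge s'\}$ and to $0$ outside $\{|z|>s\}$, with $d\chi$ compactly supported in $A(s,s')$. The forms $H_k\bar\partial\chi$ tend to $0$ in $\mathscr C^\infty$. Since $\bar\partial$ is surjective on $Y^*$, the open mapping theorem gives $w_k\to0$ in $\mathscr C^\infty(Y^*)$ with $\bar\partial w_k=H_k\bar\partial\chi$. The functions
\[
h_{k,\zeta}=\chi H_k-w_k+\sum_j\zeta_ja_j,\qquad|\zeta|\le1,
\]
are holomorphic near $Y_k=Y\setminus(A(s,r)\setminus\Omega_k)$. They tend to $\sum\zeta_ja_j$ on $K$. On $\Omega_k\cap\{|z|\ge s'\}\subset Z$, they differ from $H_k$ by a quantity bounded independently of $k$ and $\zeta$. Hence every path in this set from $|z|=s'$ to $b\Omega_k$ has $|e^{h_{k,\zeta}}\Phi|$-length at least $ck-C$, with $c>0$ and $C$ independent of $k$ and $\zeta$.

The set $Y\setminus Y_k$ is connected and not relatively compact in $Y$. By Runge's theorem we may therefore replace $\chi H_k-w_k$ and the $a_j$, for each $k$, by functions in $\Oscr(Y)$, keeping the convergence on $K$ and a length estimate of the same form. By the submersion property, for large $k$ there are $\zeta^k\to0$ with $h_{k,\zeta^k}\in X$. These functions tend to $0$ on $K$ and eventually lie in $X(E,R)$.
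\end{proof}

\begin{proof}[Proof of Theorem \ref{th:disc}]
(b) Let $f\,dz$ be a lift of $G:\D\to\Q$. A representation of $G$ by functions in $A^1$ has the form $\varphi f$ with $\varphi\in\Oscr(\D)\setminus\{0\}$. If there is one, then $G$ is tame and has no complete lift. Conversely, suppose that $G$ has no complete lift. By the preceding proof, \eqref{eq:star} fails for both $f(z)$ and $f(-z)$. By Lemma \ref{lem:wild}, $e^af$ is integrable for some $a\in\Oscr(A(t,1))$. The principal part of the Laurent series of $a$ is bounded near $\T$ and may be dropped. Then $e^af$ has components in $A^1$.

(a) The function $g_1/g_2$ corresponds to $f=(g_2^2-g_1^2,\,i(g_2^2+g_1^2),\,2g_1g_2)$, and $|f|=\sqrt2(|g_1|^2+|g_2|^2)$. If $g_1,g_2\in A^2$, then there is no complete lift by (b). Conversely, suppose that there is no complete lift. Choose $g_1,g_2$ without common zeros and $a\in\Oscr(\D)$ as above. Then $e^{a/2}g_1$ and $e^{a/2}g_2$ lie in $A^2$.

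(c) If $G$ is wild at $\infty$, apply Theorem \ref{th:finite}(b). Otherwise $G$ has a slow lift on $\C$ by Lemma \ref{lem:tame}(i). It is complete by Lemma \ref{lem:tame}(ii), since the sphere carries no nonzero holomorphic $1$-form.
\end{proof}

\section{The Gauss map assignment for complete immersions}\label{sec:fibration}

\noindent
Suppose first that all ends of $M$ are holes. By adding collars, we realise $M$ as a relatively compact Runge domain in an open Riemann surface $\widetilde M$, the inclusion being a homotopy equivalence. Then $\mathcal A=\Oscr(\widetilde M)|_M$ is a dense subspace of $\Oscr(M)$ consisting of bounded functions.

Fix $x_0\in M$. For a lift $\Phi$, let $\delta(\Phi)$ be the supremum over compact sets $K$ of the $|\Phi|$-distance from $x_0$ to $M\setminus K$. The function $\delta$ is lower semicontinuous, it is infinite exactly at complete lifts, and $\delta(e^a\Phi)\ge e^{-\sup|a|}\delta(\Phi)$.

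\begin{lemma}\label{lem:param}
Let all ends of $M$ be holes, let $k\ge0$, and let $\Phi_p$ $(p\in[0,1]^k)$ be a continuous family of lifts of maps in $\Ofc(M,\Q)$. Let $Z$ be a compact metric space, $h:[0,1]^k\times Z\to\Oscr(M)$ be continuous, $K\subset M$ be compact, and $\epsilon,R>0$. Then there is a continuous map $\tilde h:[0,1]^k\times Z\to\Oscr(M)$ such that
\begin{equation}\label{eq:param}
\sup_K|\tilde h(p,\zeta)-h(p,\zeta)|<\epsilon\quad\text{and}\quad\delta(e^{\tilde h(p,\zeta)}\Phi_p)>R\quad\text{for all }p,\zeta.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $k$. Let $k=0$. A complete lift can be written as $\varphi_0e^c\Phi$ with $\varphi_0\in\Oscr(\widetilde M,\C^*)$ and $c\in\Oscr(M)$. So $e^a\Phi$ is complete for all $a$ in the dense affine subspace $c+\mathcal A$. A partition of unity on $Z$ gives an approximation $\tilde h$ with values in this subspace.

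Let $k\ge1$ and write $p=(p',t)$. Call a continuous map $[0,1]^{k-1}\times Z\to\Oscr(M)$ \emph{admissible at $t$} if it satisfies \eqref{eq:param} for this value of $t$. This condition is open in the map and in $t$. By the induction hypothesis, there is an admissible map at each $t$.

Any two maps admissible at $t$ are joined by a path of such maps. To see this, apply the induction hypothesis, with $Z\times[0,1]$ in place of $Z$, to the linear homotopy between them. If the approximation is close enough on a large enough compact set, then the resulting path is admissible, and so are the segments joining its ends to the two given maps.

Choose $0=t_0<\cdots<t_m=1$ and maps $h_j$ admissible at every $t\in[t_{j-1},t_j]$. For $0<j<m$, join $h_j$ to $h_{j+1}$ by a path of maps admissible at $t_j$. By compactness, all these maps are admissible on a short interval $[t_j,t_j']\subset[t_j,t_{j+1})$. Let $\tilde h$ equal $h_1$ on $[0,t_1]$, run through the $j$-th path on $[t_j,t_j']$, and equal $h_{j+1}$ on $[t_j',t_{j+1}]$.
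\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fibration}]
(i)$\Rightarrow$(ii). Let $P=[0,1]^k$ and $Q=[0,1]^{k-1}\times\{0\}$. Suppose that a continuous map $P\to\Ofc(M,\Q)\times H^1(M,\R^n)$ has been lifted over $Q$ to complete immersions. Since \eqref{eq:AL} is a fibration, the lifting extends to a family $u_p\in\CMIf(M,\R^n)$, $p\in P$. Put $\Phi_p=2\partial u_p$. Let $\mathcal X$ be the set of continuous maps $h:P\to\Oscr(M)$ with $h|_Q=0$ and $\Pscr(e^{h_p}\Phi_p)=\Pscr(\Phi_p)$ for all $p$. It contains $0$ and is closed in a Fr\'echet space. For $m\ge1$, let $\mathcal X_m$ be its open subset defined by
\[
\delta(e^{h_p}\Phi_p)>m\quad\text{whenever }p_k\ge1/m.
\]

We claim that $\mathcal X_m$ is dense. As before, it suffices to approximate $0$. Lemma \ref{lem:param} gives a family $\tilde h_p$, as small as we wish on a given compact set, with $\delta(e^{\tilde h_p}\Phi_p)>2m$. By fullness and compactness of $P$, there are finitely many $a_j\in\mathcal A$ such that $\zeta\mapsto\Pscr(e^{\sum\zeta_ja_j}\Phi_p)$ is a submersion at $0$ for all $p\in P$ (see Step 1 of the proof of Theorem \ref{th:finite}). The differentials have right inverses depending continuously on $p$. So the implicit function theorem gives small continuous functions $\zeta_j(p)$, vanishing on $Q$, such that
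\[
h_p=\min(1,mp_k)\,\tilde h_p+\sum_j\zeta_j(p)a_j
\]
defines an element of $\mathcal X$. As the $a_j$ are bounded, it lies in $\mathcal X_m$ once the $\zeta_j(p)$ are small enough. This proves the claim.

By Baire's theorem there is $h\in\bigcap_m\mathcal X_m$. The immersions $u_p(x_0)+\Re\int_{x_0}e^{h_p}\Phi_p$ are complete, have the same Gauss map and flux as $u_p$, and equal $u_p$ for $p\in Q$.

(ii)$\Rightarrow$(iii). Compose with the projection onto the first factor.

(iii)$\Rightarrow$(i). Suppose that (iii) holds and that $M$ has a puncture $x$. Assume first that $M$ is not the plane. The inclusions $\CMIfc\hookrightarrow\CMIf$ and $\Ofc\hookrightarrow\Of$ are weak homotopy equivalences, by \cite[Theorem 6.1(c)]{AL2} and \cite[Theorem 1.2(a)]{AL}. Let $u\in\CMIfc(M,\R^n)$ and $G=\Gscr(u)$. Comparing the homotopy sequences of the two fibrations, we see that every path component of $\Gscr^{-1}(G)\subset\CMIf(M,\R^n)$ contains a complete immersion. By \cite[Section 4]{AL}, the map $u'\mapsto\partial u'/\partial u$ is a weak homotopy equivalence from $\Gscr^{-1}(G)$ to $\mathscr C(M,\C^*)$. Hence
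\begin{equation}\label{eq:classes}
\begin{array}{c}
\text{every homotopy class of maps $M\to\C^*$ contains}\\
\text{$\partial u'/\partial u$ for some complete $u'\in\Gscr^{-1}(G)$.}
\end{array}
\end{equation}

We can choose $u$ so that $G$ extends holomorphically across $x$. If $M$ has no hole, take a full complete immersion of finite total curvature, which exists by \cite[Theorem 1.2]{ALo2}. If $M$ has a hole, take the Gauss map of a full complete immersion of $M\cup\{x\}$, which exists by \cite{AL2}. Its restriction to $M$ lies in $\Ofc(M,\Q)$ by Theorem \ref{th:finite}(a) and (b).

By Lemma \ref{lem:tame}, every complete lift of $G$ has a pole at $x$. So the quotients in \eqref{eq:classes} are meromorphic at $x$, and their orders there are bounded above. If $M$ has another end, then a small loop around $x$ is nonzero in $H_1(M,\Z)$, and this contradicts \eqref{eq:classes}. If $x$ is the only end, then the quotients are constant. This also contradicts \eqref{eq:classes}, since $M$ has positive genus.

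Finally, let $M=\C$. For $w\in\C^{n-2}$ put $q=\sum w_j^2$ and
\[
\nu(w)=(1-q,\ i(1+q),\ 2w_1,\ldots,2w_{n-2}),
\]
which is a nonzero null vector. Let $w^0(z)=(e^z,e^{2z},\ldots,e^{(n-2)z})$. Interpolating between Taylor polynomials of high degree, we get a continuous path $w^t$, $t\in[0,1]$, of entire maps, polynomial for $t>0$, such that each $f_t=\nu\circ w^t$ defines a full map $G_t:\C\to\Q$. By Theorem \ref{th:disc}(c), this is a path in $\Ofc(\C,\Q)$.

The map $G_0$ is wild. Otherwise some $e^{-a}f_0\,dz$ would be slow, so the zero-free entire functions $e^{-a}$ and $e^{z-a}$ would have order at most $1/2$ and would both be constant. By the proof of Theorem \ref{th:finite}(b), $e^hf_0\,dz$ is therefore complete for a dense set of $h\in\Oscr(\C)$. Choose such an $h$ that is not constant. By (iii), there is a path of complete lifts $\Phi_t$ of $G_t$ with $\Phi_0=e^hf_0\,dz$. For $t>0$, Lemma \ref{lem:tame} shows that $\Phi_t=c_tf_t\,dz$ with $c_t$ constant. Then $c_t\to e^h$ as $t\to0$, which is impossible.
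\end{proof}

\end{document}
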